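\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem*{hales}{Theorem H}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\newtheorem{remark}[pro]{Remark}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\W{\mathcal{W}}
\def\F{\mathcal{F}}

\title{Face-centered cubic crystallization for steep pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the energy per point of configurations of prescribed density in $\R^3$, for a class of repulsive pair potentials that contains inverse powers, Gaussians and Yukawa potentials. We prove that if the potential is steep enough at the nearest neighbor distance, then the face-centered cubic lattice minimizes the energy among all configurations. It is the only minimizer among periodic configurations and among stationary point processes. This covers $r^{-s}$ for all large $s$, and the Gaussian core and Yukawa models at low density. As in an argument of Borodin and Serfaty on the line, we work on a torus, sort the pairs of points into shells, and use convexity in each shell. The identity that fixes the mean spacing on the line is replaced by a volume inequality, which we derive from the proof of the Kepler conjecture.
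\end{abstract}

\noindent{\bf keywords:} crystallization, face-centered cubic lattice, Riesz energy, Gaussian core model, stationary point processes, Kepler conjecture.

\tableofcontents

\section{Introduction}

Our purpose is to identify the ground state of a system of points in three-dimensional space that repel each other through a steep pair potential $f$. For a periodic configuration $X$ with $N$ points per period, and for a stationary point process of intensity $\rho$ and two-point correlation function $\rho_2$, the energy per point is respectively
$$
\frac1N\sum_{x\in X/\Gamma}\ \sum_{y\in X\setminus\{x\}} f(|x-y|)
\qquad\text{and}\qquad
\W=\frac1\rho\int_{\R^3} f(|x|)\,\rho_2(0,x)\,dx ,
$$
where $\Gamma$ is the lattice of periods. The crystallization conjecture \cite{BL} predicts that for natural potentials the minimum at fixed density is attained by a periodic arrangement. For $f(r)=r^{-s}$ with $s$ large, and for the Gaussian and Yukawa potentials at low density, this arrangement is expected to be the face-centered cubic (fcc) lattice, cf. \cite{BL,Lewin,Stillinger,CKS}. We prove that it is.

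Let us recall what is known. On the line, convexity gives the optimality of $\Z$ \cite{Ventevogel}. In the plane, crystallization was proved for sticky disks in \cite{HR} and for potentials with a narrow well in \cite{Theil}, and the universal optimality of the triangular lattice is the subject of the recent preprint \cite{OAI}. In dimensions $8$ and $24$, universal optimality is proved in \cite{CKMRV} by linear programming. As explained there, the linear programming bounds do not appear to be sharp in dimension $3$.

In dimension $3$ we know of three kinds of results. The first compares lattices only: see \cite{Ryshkov} for large $s$ and \cite{LW} for the Yukawa potential. The second describes the limit $s\to\infty$, in which energy minimization turns into sphere packing \cite{BHS07}. It cannot single out fcc, because all stackings of triangular layers have the same density. The third, and the closest to ours, is the theorem of Flatley and Theil \cite{FT}, who obtain fcc crystallization for energies that include a three-body term. To our knowledge, fcc had not been shown to minimize a Riesz, Gaussian or Yukawa energy among all configurations, for any value of the parameters.

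\medskip

We measure the steepness of $f$ by $s_f(r)=-rf'(r)/f(r)$, and we assume that $s_f(r)$ is nondecreasing and $s_f(r)/r^2$ is nonincreasing. Let $a$ be the nearest neighbor distance of the fcc lattice of density $\rho$. We show that there is an absolute constant $s_0$ such that the following holds whenever $s_f(a)\ge s_0$.
\begin{itemize}
\item The fcc lattice is the unique minimizer of the energy among periodic configurations of density $\rho$. The excess energy controls the distance of each neighbor shell to that of fcc (Theorem \ref{th1}).
\item A stationary point process of intensity $\rho$ minimizes $\W$ if and only if it is almost surely a congruent copy of this lattice (Theorem \ref{th2}).
\item No configuration of density $\rho$, periodic or not, has a lower energy (Corollary \ref{cor1}).
\item For $s\ge s_0$, the constant $C_{s,3}$ in the asymptotics of the minimal Riesz $s$-energy of $N$ points is the Epstein zeta function of the fcc lattice of density one (Corollary \ref{cor2}).
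\end{itemize}
Some hypothesis of steepness is necessary, since the body-centered cubic lattice beats fcc for the Gaussian at high density \cite{Stillinger}. Our constant $s_0$ comes from a compactness argument and is not explicit.

\medskip

Our treatment of point processes follows the work of Borodin and Serfaty \cite{BS}. They measure the order of a stationary process by closing a large window into a torus and reading the expected energy off the two-point function. Our lower bound for the energy on the torus resembles theirs on the line, where they argue as follows \cite[Section 2.6]{BS}, adapting \cite{SS}. The pairs of points are sorted into first neighbors, second neighbors, and so on. The sum of the distances between $k$-th neighbors is $k$ times the length of the torus. Convexity, applied for each $k$, then shows that equal spacing is best.

In three dimensions neither the notion of $k$-th neighbor nor this identity is available. We obtain substitutes in two steps. First, we use the local inequalities behind the proof of the Kepler conjecture \cite{Hales,HF} to show that the volume of the torus bounds the mean squared bond length, with a fixed gain for each defect. Second, we show that away from defects and stacking faults the mean squared distance in each shell is bounded by the mean squared bond length, times the factor it has in the lattice. Both bounds are exact to first order at fcc. This is needed, because a stacking fault costs an energy that is exponentially small in the steepness.

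The division into defects and regular regions, and the resummation of long bonds into short ones, go back to \cite{Theil,FT}. The iterated quadrilateral inequality of our second step is familiar from the work of Enflo \cite{Enflo}. The only deep input is Theorem H below, whose published proof is computer-assisted.

\medskip

The plan is as follows. Section \ref{sec2} gives the definitions and the results on sphere packings that we use. In Section \ref{sec3} we estimate the volume, and in Section \ref{sec4} the energy. Section \ref{sec5} combines the two estimates, first on a torus and then for point processes. Section \ref{sec6} collects some consequences.

\section{Definitions and background}\label{sec2}

\subsection{The potentials}

\begin{defi}
A $C^1$ function $f:(0,\infty)\to(0,\infty)$ is \emph{admissible} if $s_f(r)=-rf'(r)/f(r)$ is positive and nondecreasing, and $s_f(r)/r^2$ is nonincreasing.
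\end{defi}

For $r^{-s}$, $e^{-\alpha r^2}$ and $e^{-\lambda r}/r$, the function $s_f(r)$ equals $s$, $2\alpha r^2$ and $1+\lambda r$, so these potentials are admissible. The class is invariant under dilations and under multiplication by positive constants. Until Section \ref{sec6} we therefore take $a=1$ and $f(1)=1$, and we write $s=s_f(1)$. The fcc lattice and its covolume are then
$$
\Lambda=2^{-1/2}\{z\in\Z^3:\ z_1+z_2+z_3\text{ even}\},\qquad v_0=2^{-1/2}.
$$
The letters $C,c$ denote positive absolute constants, and ``$s$ large'' means larger than an absolute constant.

Put $F(t)=f(\sqrt t)$ and $w(r)=\frac12 s_f(r)f(r)=-r^2F'(r^2)$. Since $-F'(t)/F(t)=s_f(\sqrt t)/(2t)$ is nonincreasing, $F$ is log-convex, and hence convex. This gives
\begin{align}
F(1+t)&\ge e^{-st/2} &&(t>-1),\label{f1}\\
f(d)&\ge f(r)-w(r)\left(d^2/r^2-1\right) &&(d,r>0).\label{f2}
\end{align}
The two monotonicity assumptions also give
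\begin{equation}\label{f3}
f(r)\le (r_0/r)^s f(r_0),\qquad w(r)\le \tfrac s2\, r^2f(r)\qquad (1\le r_0\le r).
\end{equation}
We define the energy, the virial, the pressure and the chemical potential of $\Lambda$ by
$$
\zeta=\sum_{z\in\Lambda\setminus\{0\}}f(|z|),\qquad
W=\sum_{z\in\Lambda\setminus\{0\}}w(|z|),\qquad
p=\frac{2W}{3v_0},\qquad \mu=\zeta+pv_0 .
$$
There are $12$ vectors of length $1$ in $\Lambda$ and $6$ of length $\sqrt2$, and the other nonzero vectors have length at least $\sqrt3$. As $w(1)=s/2$, \eqref{f3} shows that for $s$ large
\begin{equation}\label{pmu}
5s\le p\le 7s,\qquad \mu\le 5s .
\end{equation}

\subsection{The energy on a torus and for a point process}

Let $X\subset\R^3$ be locally finite and invariant under a lattice $\Gamma$. We set $\T=\R^3/\Gamma$, $N=\#(X/\Gamma)$ and
$$
E(X)=\sum_{x\in X/\Gamma}\ \sum_{y\in X\setminus\{x\}}f(|x-y|).
$$
For a simple stationary point process $X$ of intensity $\rho$ we set
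$$
\W=\frac1\rho\,\E\sum_{x\in X\cap[0,1)^3}\ \sum_{y\in X\setminus\{x\}}f(|x-y|).
$$
This agrees with the formula of the introduction when $\rho_2$ exists, cf. \cite[Section 3.1]{BS}.

A \emph{bond} is a pair of points of $X$ at distance less than $1.2$. The \emph{shell} of $x$ is the set of points bonded to $x$. Let $u_1,\dots,u_{12}$ be the unit vectors of $\Lambda$. If the shell of $x$ has twelve points $y_i$, we put
$$
\Delta(x)=\min\Big\{1,\ \min\sum_{i=1}^{12}|y_i-x-Ou_i|^2\Big\},
$$
where the inner minimum is over $O\in O(3)$ and over the labelings. Otherwise we put $\Delta(x)=1$.

\begin{remark}\label{rigid}
If $X\neq\emptyset$ and $\Delta\equiv0$, then $X$ is congruent to $\Lambda$. Indeed, two bonded points lie in a common unit tetrahedron, and both their shells are given by the unit vectors of the lattice that its edges generate. So $X$ contains a copy of $\Lambda$. Any further point would be at distance less than $1$ from this copy, which is excluded.
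\end{remark}

\subsection{Background on sphere packings}

A \emph{close packing} is one of the usual stackings of triangular layers, with minimal distance $1$. We use the following classical facts, see \cite[Chapter 1]{DSP}.
\begin{itemize}
\item[-] A close packing is the vertex set of a face-to-face tiling by regular tetrahedra and octahedra, which we call \emph{cells}. Each vertex lies in $8$ tetrahedra and $6$ octahedra, and each edge lies in two of each. The cells are the sets of points whose contact graph is that of a tetrahedron or an octahedron.
\item[-] The only possible distances below $\sqrt3$ are $1$, $\sqrt2$ and $\sqrt{8/3}$. A pair at distance $\sqrt2$ is a diagonal of exactly one octahedron, and the common neighbors of the pair are the other four vertices.
\item[-] Each shell is either \emph{cubic}, i.e. congruent to that of $\Lambda$, or \emph{hexagonal}. A hexagonal shell contains two points at distance $\sqrt{8/3}$.
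\item[-] A nonempty packing of unit diameter, in which the points touching any given point form a cubic or hexagonal shell, is a close packing.
\end{itemize}

A set $Y\subset\R^3$ is a \emph{packing of diameter $D$} if its points are at distance at least $D$ from each other. It is \emph{saturated} if no point can be added. A \emph{quasi-regular triangle} is a triangle with vertices in $Y$ and sides at most $1.255D$. Those with a vertex at $x$ project to arcs on the unit sphere centered at $x$, and these arcs cut the sphere into \emph{standard regions}.

Let $\omega_3$ and $\omega_4$ be the solid angles at a vertex of the regular tetrahedron and octahedron, so that $8\omega_3+6\omega_4=4\pi$. Let $\delta_{\rm oct}\approx0.7209$ be the packing density in the regular octahedron, and $\kappa=1/(24\delta_{\rm oct})$. For a spherical triangle, resp. quadrilateral, $\mathcal R$ of area $|\mathcal R|$ we put
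\begin{equation}\label{defb}
b(\mathcal R)=\tfrac{\sqrt2}{48}+\kappa(|\mathcal R|-\omega_3),\qquad\text{resp.}\qquad
b(\mathcal R)=\tfrac{\sqrt2}{18}+\kappa(|\mathcal R|-\omega_4).
\end{equation}
The two constant terms are the volumes of the regular unit cells divided by their numbers of vertices.

\begin{hales}[Hales, Ferguson \cite{Hales,HF}]
To each saturated packing $Y$ of diameter $D$ one can attach sets $VC(x)$ for $x\in Y$, a family $\mathcal Q$ of tetrahedra with vertices in $Y$, and numbers $A(Q,x)$ for the vertices $x$ of each $Q\in\mathcal Q$. The construction commutes with translations and has the following properties.
\begin{enumerate}
\item[(H1)] The sets $VC(x)$ are bounded and partition $\R^3$ up to a null set. For almost every $z\in VC(x)$, the segment from $x$ to $z$ crosses no quasi-regular triangle.
\item[(H2)] Each $Q\in\mathcal Q$ has five edges of length at most $1.255D$ and a sixth of length at most $\sqrt2D$. The sum of $A(Q,x)$ over the four vertices of $Q$ is zero.
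\item[(H3)] The number $V(x)=|VC(x)|+\sum_{Q\ni x}A(Q,x)$ is at least $D^3v_0$. For each $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. If $V(x)\le D^3(v_0+\varepsilon')$, then exactly twelve other points of $Y$ lie within $1.25D$ of $x$, and they are within $\varepsilon D$ of a cubic or hexagonal shell of radius $D$ centered at $x$.
\item[(H4)] Let $V(x,\mathcal R)$ be the part of $V(x)$ that comes from the portion of $VC(x)$, and from the tetrahedra $Q\ni x$, in the cone over the standard region $\mathcal R$. Then $V(x)=\sum_{\mathcal R}V(x,\mathcal R)$. If $\mathcal R$ is a triangle or a quadrilateral, then $V(x,\mathcal R)\ge D^3\,b(\mathcal R)$.
\end{enumerate}
\end{hales}

Here is the dictionary with \cite{Hales}, where $D=2$. The family $\mathcal Q$ is the $Q$-system of Section 2, the sets $VC(x)$ are the $V$-cells of Section 3, and $A$ is the function $A_1$ of Section 5. The scores of a star and of a standard region are
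$$
\sigma=\tfrac{16\pi}{3}-4\delta_{\rm oct}V(x),\qquad
\sigma_{\mathcal R}=\tfrac43|\mathcal R|-4\delta_{\rm oct}V(x,\mathcal R).
$$
The first part of (H3) is the bound $\sigma\le 8\,pt$ of Theorem 1.6. The second part is the description of the maximizers in Theorem 1.7, combined with the compactness of the space of decomposition stars and the continuity of $\sigma$ on it. The inequality in (H4) is the bound $\sigma_{\mathcal R}\le 1\,pt$ for triangles and $\sigma_{\mathcal R}\le0$ for quadrilaterals, from Section 6. See also the revision \cite{Rev}.

\section{Calculation of the volume}\label{sec3}

In this section and the next, $s$ is large, $\Gamma$ has no nonzero vector shorter than $100$, and $X$ is a $\Gamma$-periodic packing of diameter $D$, where
\begin{equation}\label{defD}
D^2=1-\frac{2\log(3s)}{s}.
\end{equation}
Note that $D\to1$ as $s\to\infty$. Points, bonds and cells are always counted modulo $\Gamma$. For a segment $e$ of length $\ell$ we write $t_e=\ell^2-1$.

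\subsection{A single cell}

Let $T$ be a convex polytope close to a regular unit tetrahedron or octahedron, with the same combinatorial type. For a vertex $x$ of $T$, let $b(x,T)$ be the value of \eqref{defb} for the region cut out by $T$ at $x$. We put
$$
g(T)=|T|-\sum_{x\text{ vertex of }T}b(x,T).
$$

\begin{lem}\label{cell}
There is $C_0$ such that, for $T$ close enough to a regular cell,
$$
g(T)\ge\sum_{e\text{ edge of }T}\Big(\alpha_Tt_e-\frac{C_0}4\,t_e^2\Big),
$$
where $\alpha_T=\sqrt2/48$ for tetrahedra and $\alpha_T=\sqrt2/24$ for octahedra.
\end{lem}

\begin{proof}
Both regular polytopes are infinitesimally rigid, with $6=12-6$ and $12=18-6$ edges. So the $t_e$ are local coordinates on the space of shapes, and $g$ is a smooth function of them. It vanishes at the regular shape $T_0$. The symmetries of $T_0$ are transitive on edges, so all first derivatives of $g$ at $T_0$ are equal. Dilations preserve solid angles, hence $g=|T_0|((1+t)^{3/2}-1)$ when all $t_e$ equal $t$. The common derivative is thus $\frac32|T_0|$ divided by the number of edges. Since $|T_0|=\sqrt2/12$, resp. $\sqrt2/3$, this is $\alpha_T$, and Taylor's formula gives the result.
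\end{proof}

\subsection{Defects and good points}

We fix a small absolute constant $\eta\le1/100$. We require that Lemma \ref{cell} apply, and that $b(x,T)>0$, when the vertices of $T$ are within $\eta$ of those of a regular cell. We also require that
\begin{equation}\label{eta}
5\eta\, C_0\le \sqrt2/48,\qquad 15\eta\,(7C_0+1)\le1 ,
\end{equation}
and that the piecewise affine maps introduced below be $1.1$-bi-Lipschitz.

\begin{lem}\label{compact}
There are $c_1\in(0,v_0)$, $R\ge30$ and $D_0<1$ with the following property. Let $Y$ be a saturated packing of diameter $D\in[D_0,1]$, let $x\in Y$, and assume that $V(y)\le D^3(v_0+c_1)$ for all $y\in Y\cap B(x,R)$. Then there are a close packing $Z\ni x$ and an injection $\psi:Z\cap B(x,20)\to Y$ that moves points by at most $\eta$ and whose image contains $Y\cap B(x,19)$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $x=0$, $c_1\to0$, $R\to\infty$ and $D\to1$. They are uniformly separated, so a subsequence converges locally to a packing $Z\ni 0$ of diameter $1$. By (H3), every point of $Z$ has a cubic or hexagonal shell. Hence $Z$ is a close packing, and local convergence provides $\psi$, a contradiction.
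\end{proof}

Let $Y\supset X$ be a maximal $\Gamma$-periodic packing of diameter $D$. It is saturated.

\begin{defi}
A point $y\in Y$ is a \emph{defect} if $y\notin X$ or $V(y)>D^3(v_0+c_1)$. A point of $X$ is \emph{good} if there is no defect within distance $R$ of it, and \emph{bad} otherwise.
\end{defi}

Let $n_d$ and $n_b$ be the numbers of defects and of bad points. Since $X$ is separated,
\begin{equation}\label{nb}
n_b\le Cn_d .
\end{equation}

Let $x$ be good. Then $X=Y$ in $B(x,R)$, and Lemma \ref{compact} applies. We cut each octahedron of $Z$ into eight tetrahedra at its barycenter, and extend $\psi$ affinely on all tetrahedra, sending barycenters to barycenters. On $B(x,15)$ this extension differs from the identity by a $C\eta$-Lipschitz map. It therefore carries the cells of $Z$ to a face-to-face tiling of a neighborhood of $B(x,10)$ by nearly regular tetrahedra and octahedra with vertices in $X$. We call these the \emph{cells} of $X$. Their edges are exactly the bonds, so they are determined by the bond graph and do not depend on $\psi$. Every bond near $x$ has $D^2-1\le t_e\le5\eta$.

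We call a good point \emph{cubic} or \emph{hexagonal} according to its shell in $Z$, and we let $n_h$ be the number of hexagonal points. A bond or a cell is \emph{active} if it has a good vertex. Each active bond lies in two active tetrahedra and two active octahedra. We write
$$
\Theta=\sum_{e\text{ active}}t_e,\qquad n_*=n_b+n_h .
$$

\begin{lem}\label{local}
Let $y$ be a vertex of an active cell. The standard regions at $y$ are cut out by the $14$ cells $T\ni y$; we denote their contributions by $V(y,T)$. We have
$$
V(y,T)\ge D^3b(y,T),\qquad \sum_{T\ni y}b(y,T)=v_0 .
$$
Moreover, $\sum_{y\text{ vertex of }T}V(y,T)=|T|$ for every active cell $T$.
\end{lem}

\begin{proof}
Near a good point, the pairs at distance at most $1.255D$ are exactly the bonds. So the quasi-regular triangles at $y$ are the faces of cells that contain $y$, which identifies the standard regions. The inequality is then (H4). The solid angles at $y$ add up to $4\pi=8\omega_3+6\omega_4$, and $8\cdot\frac{\sqrt2}{48}+6\cdot\frac{\sqrt2}{18}=v_0$. This gives the first identity.

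Let $T$ be active. All its faces are quasi-regular triangles. By (H1), almost every point of $T$ belongs to $VC(y)$ for some vertex $y$ of $T$. Also by (H1), the portion of $VC(y)$ in the cone of $T$ at $y$ lies in $T$, up to a null set. So these portions have total volume $|T|$.

Now let $Q\in\mathcal Q$ contain a vertex of $T$. By (H2), five edges of $Q$ are bonds, and the sixth is a bond or a diagonal of an octahedron. In both cases the vertices of $Q$ belong to a single cell. Thus $Q$ contributes to $V(y,T)$ exactly when $y\in Q\subset T$. By (H2), its contributions to the different vertices of $T$ cancel.
\end{proof}

\subsection{The volume inequality}

\begin{pro}\label{volume}
For $s$ large,
$$
|\T|-Nv_0\ \ge\ \frac{v_0}4\,\Theta-C_0\sum_{e\text{ active}}t_e^2+c\,n_b .
$$
\end{pro}

\begin{proof}
By (H1), (H2) and periodicity, $|\T|=\sum_{y\in Y/\Gamma}V(y)$. The last identity of Lemma \ref{local} turns this into
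$$
|\T|=\sum_{T\text{ active}}g(T)+\sum_{y\in Y/\Gamma}U(y),\qquad
U(y)=V(y)-\sum_{T\ni y,\ T\text{ active}}\big(V(y,T)-b(y,T)\big).
$$
There are three cases for $U(y)$.
\begin{itemize}
\item[-] If $y$ is good, all its cells are active, and $U(y)=v_0$.
\item[-] If $y$ is a bad vertex of an active cell, then by Lemma \ref{local} and the positivity of $b$,
$$
U(y)=\sum_{T\ni y\text{ inactive}}V(y,T)+\sum_{T\ni y\text{ active}}b(y,T)\ge D^3v_0 .
$$
\item[-] Otherwise $U(y)=V(y)\ge D^3v_0$.
\end{itemize}
Every defect falls in the third case, because it is at distance at least $R$ from all good points. A defect in $X$ has $V(y)>D^3(v_0+c_1)$. A defect outside $X$ is not counted in $N$ and has $V(y)\ge D^3c_1$. Hence
$$
\sum_{y\in Y/\Gamma}U(y)\ge Nv_0-(1-D^3)v_0\,n_b+D^3c_1n_d .
$$

Next we sum Lemma \ref{cell} over the active cells. An active bond receives the linear coefficient $2\cdot\frac{\sqrt2}{48}+2\cdot\frac{\sqrt2}{24}=\frac{v_0}4$. Any other edge of an active cell has bad endpoints, so there are at most $Cn_b$ such edges. By \eqref{eta}, such an edge gives a nonnegative term if $t_e\ge0$. If $t_e<0$, it gives at least $-C(1-D^2)$. Therefore
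$$
|\T|-Nv_0\ge\frac{v_0}4\Theta-C_0\sum_{e\text{ active}}t_e^2+D^3c_1n_d-C(1-D)\,n_b .
$$
We conclude by \eqref{nb}, since $D\to1$ as $s\to\infty$.
\end{proof}

\section{Calculation of the energy}\label{sec4}

We write $E(X)=E_{\rm near}+E_{\rm far}$, where $E_{\rm near}$ is the contribution of the pairs at distance at most $1.7$.

\subsection{The nearest shells}

\begin{pro}\label{near}
For $s$ large,
$$
E_{\rm near}\ge N\big(12+6f(\sqrt2)\big)+2\sum_{e\text{ active}}\big(F(1+t_e)-1\big)-w(\sqrt2)\,\Theta+c\,f(1.66)\,n_h-Cn_b .
$$
\end{pro}

\begin{proof}
We keep three families of pairs. Their lengths are within $2\eta$ of $1$, $\sqrt2$ and $\sqrt{8/3}$, so the families are disjoint.

The first family consists of the active bonds. There are at least $6(N-n_b)$ of them, so they contribute at least $12(N-n_b)+2\sum(F(1+t_e)-1)$.

The second consists of the diagonals of the active octahedra. We recall the quadrilateral inequality: for any four points,
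\begin{equation}\label{quad}
|y_1-y_3|^2+|y_2-y_4|^2\le|y_1-y_2|^2+|y_2-y_3|^2+|y_3-y_4|^2+|y_4-y_1|^2 .
\end{equation}
The difference of the two sides is $|y_1-y_2+y_3-y_4|^2$. Let $T$ be an active octahedron with diagonals of lengths $d_1,d_2,d_3$. Adding \eqref{quad} over its three equators gives $\sum_i(d_i^2/2-1)\le\frac14\sum_{e\subset T}t_e$. By \eqref{f2},
$$
2\sum_{i=1}^3f(d_i)\ge6f(\sqrt2)-\tfrac12w(\sqrt2)\sum_{e\subset T}t_e .
$$
There are at least $N-n_b$ active octahedra. Each active bond lies in two of them, and they have at most $Cn_b$ other edges. Since $w(\sqrt2)\le C$ by \eqref{f3}, this family contributes at least $6f(\sqrt2)N-w(\sqrt2)\Theta-Cn_b$.

Finally, the shell of a hexagonal point contains two points whose distance is within $2\eta$ of $\sqrt{8/3}$, hence less than $1.66$. A given pair lies in at most $C$ shells. These pairs contribute at least $c\,f(1.66)\,n_h$.
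\end{proof}

\subsection{Lattice coordinates}

The \emph{depth} $d(x)\in[0,\infty]$ of $x\in X$ is its distance to the set of points of $X$ that are bad or hexagonal. For $r\ge1$,
\begin{equation}\label{shallow}
\#\{x\in X/\Gamma:\ d(x)<20r\}\le Cr^3n_* .
\end{equation}
A \emph{frame} at a cubic point $x$ is a bond-preserving bijection from the shell of $0$ in $\Lambda$ to the shell of $x$. There are $48$ frames at $x$, and they are permuted by the point group $G$ of $\Lambda$. A frame extends to a piecewise affine $1.1$-bi-Lipschitz map from the union of the $14$ cells at $0$ onto the union of the $14$ cells at $x$.

\begin{lem}\label{chart}
If $d(x)\ge10$, each frame at $x$ extends to an injective $1.1$-Lipschitz map
$$
\phi:\Lambda\cap B(0,d(x)/2)\to X,\qquad \phi(0)=x .
$$
If $v\in\Lambda$, $|v|\le d(x)/4$ and $d(\phi(v))\ge10$, then $\phi(v+\cdot)$ restricts to a frame at $\phi(v)$. It agrees with the extension of that frame wherever both are defined.
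\end{lem}

\begin{proof}
Cells have diameter less than $2$, and the cells cover a ball of radius $10$ around each good point. By connectedness, the ball $\mathcal B=B(x,d(x)-2)$ is covered by cells whose vertices are all cubic.

The inverses of the extended frames at these vertices form an atlas on $\mathcal B$. A transition map is an isometry on each cell, and these isometries agree across common faces. So it is locally a single isometry that takes a cell of $\Lambda$ to a cell of $\Lambda$. This isometry preserves $\Lambda$, because the edges of a cell generate $\Lambda$.

Since $\mathcal B$ is simply connected, the chart given by the frame at $x$ continues to a developing map $\Psi:\mathcal B\to\R^3$. This map is a local homeomorphism, it is locally $1.1$-bi-Lipschitz, and $\Psi^{-1}(\Lambda)=X\cap\mathcal B$. A segment issued from $0$ of length less than $d(x)/2$ lifts to a path issued from $x$ of length less than $0.55\,d(x)$. This path stays in a compact subset of $\mathcal B$. Lifting all such segments gives a continuous right inverse $\phi$ of $\Psi$ on $B(0,d(x)/2)$.

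Being a right inverse, $\phi$ is injective. It is $1.1$-Lipschitz locally, hence globally, because its domain is convex. Locally it coincides with extended frames composed with symmetries of $\Lambda$. Two such maps that agree on an open set agree on every connected common domain containing that set. This gives the last assertion.
\end{proof}

\subsection{The distant shells}

Fix $z\in\Lambda$ with $r=|z|\ge\sqrt3$. Let $\F$ be the set of pairs $(x,\phi)$, modulo $\Gamma$, where $d(x)\ge20r$ and $\phi$ extends a frame at $x$. Let $N_r=\#\F/48$, so that $N-Cr^3n_*\le N_r\le N$ by \eqref{shallow}. For $u\in\Lambda$ with $0<|u|\le r$ we put
$$
q(u)=\frac1{48\,|u|^2}\sum_{(x,\phi)\in\F}|\phi(u)-\phi(0)|^2 .
$$
The next lemma plays the role of the identity for $k$-th neighbors on the line.

\begin{lem}\label{shell}
We have $q(z)\le N_r+\frac16\Theta+Cr^3n_*$.
\end{lem}

\begin{proof}
The function $q$ is $G$-invariant, since $G$ permutes the frames. We first show that the base point in its definition can be moved.

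For $v\in\Lambda$ with $|v|\le r$, let $\tau_v(x,\phi)=(\phi(v),\phi(v+\cdot))$. By Lemma \ref{chart}, $\tau_v$ sends $\F$ to framed points of depth at least $18r$, and $\tau_{-v}\tau_v$ is the identity on $\F$. So $\tau_v\F$ and $\F$ have the same cardinality. By \eqref{shallow}, $\tau_v\F\setminus\F$ has at most $Cr^3n_*$ elements, and then so does $\F\setminus\tau_v\F$. Since the maps $\phi$ are $1.1$-Lipschitz,
\begin{equation}\label{shift}
\frac1{48\,|u|^2}\sum_{(x,\phi)\in\F}|\phi(v+u)-\phi(v)|^2=q(u)+O(r^3n_*).
\end{equation}

We deduce two rules, for nonzero lattice vectors. If $m$ is an integer with $0<|mu|\le r$, the Cauchy--Schwarz inequality and \eqref{shift} give
\begin{equation}\label{rule1}
q(mu)\le q(u)+Cr^3n_* .
\end{equation}
Suppose next that $u\perp v$, $|u+v|\le r$ and $u-v\in G(u+v)$. We apply \eqref{quad} to $\phi(0),\phi(u),\phi(u+v),\phi(v)$ and sum over $\F$. By \eqref{shift} and $G$-invariance,
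$$
2|u+v|^2q(u+v)\le2|u|^2q(u)+2|v|^2q(v)+C|u+v|^2r^3n_* .
$$
As $|u+v|^2=|u|^2+|v|^2$, it follows that
\begin{equation}\label{rule2}
q(u+v)\le\max\{q(u),q(v)\}+Cr^3n_* .
\end{equation}

At least one coordinate of $\sqrt2z$ is even. We may assume it is the third, and then the first two have the same parity. Hence $z=m_1a_1+m_2a_2+m_3a_3$ with integers $m_i$ and
$$
a_1=2^{-1/2}(1,1,0),\qquad a_2=2^{-1/2}(1,-1,0),\qquad a_3=2^{-1/2}(0,0,2).
$$
These vectors are orthogonal, and changing the sign of any one of them is an element of $G$. Moreover $a_3=2^{-1/2}(1,0,1)+2^{-1/2}(-1,0,1)$ is a sum of unit vectors to which \eqref{rule2} applies. All unit vectors of $\Lambda$ are $G$-equivalent. So at most three applications of each rule give $q(z)\le q(a_1)+Cr^3n_*$.

Finally, by \eqref{shallow},
$$
q(a_1)=\frac1{12}\sum_{d(x)\ge20r}\ \sum_{\text{bonds }e\ni x}(1+t_e)=N_r+\frac16\Theta+O(r^3n_*).\qedhere
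$$
\end{proof}

\begin{pro}\label{far}
For $s$ large,
$$
E_{\rm far}\ge\sum_{z\in\Lambda,\ |z|\ge\sqrt3}\Big(Nf(|z|)-\frac16w(|z|)\,\Theta\Big)-Cs\,(0.96)^sf(1.66)\,n_* .
$$
\end{pro}

\begin{proof}
Let $d(x)\ge20\sqrt3$ and let $\phi$ extend a frame at $x$. The points of $X$ within distance $1.7$ of $x$ are the $\phi(z)$ with $|z|\le\sqrt2$. By injectivity, the points $\phi(z)$ with $\sqrt3\le|z|\le d(x)/20$ are distinct and lie at distance more than $1.7$ from $x$. We keep only these pairs and average over the $48$ frames.

The contribution of a given $z$, with $r=|z|$, is then estimated by \eqref{f2} and Lemma \ref{shell}:
\begin{align*}
\frac1{48}\sum_{(x,\phi)\in\F}f(|\phi(z)-x|)&\ge N_rf(r)-w(r)\big(q(z)-N_r\big)\\
&\ge Nf(r)-\frac16w(r)\,\Theta-Cr^3\big(f(r)+w(r)\big)n_* .
\end{align*}
It remains to sum the errors. By \eqref{f3}, for $s\ge9$,
$$
\sum_{|z|\ge\sqrt3}|z|^3\big(f(|z|)+w(|z|)\big)\le s\,f(1.66)\sum_{|z|\ge\sqrt3}|z|^5\Big(\frac{1.66}{|z|}\Big)^s\le Cs\Big(\frac{1.66}{\sqrt3}\Big)^sf(1.66),
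$$
and $1.66/\sqrt3<0.96$.
\end{proof}

\section{Optimization over configurations and processes}\label{sec5}

\subsection{Periodic configurations}

\begin{theo}\label{th1}
There is an absolute constant $s_0$ with the following property. Let $f$ be admissible, with $f(1)=1$ and $s_f(1)\ge s_0$. Then there is $c_f>0$ such that every periodic configuration $X\subset\R^3$ satisfies
\begin{equation}\label{main}
E(X)-N\zeta+p\,\big(|\T|-Nv_0\big)\ \ge\ c_f\sum_{x\in X/\Gamma}\Delta(x).
\end{equation}
In particular, if $X$ has density $1/v_0$, then $E(X)\ge N\zeta$, with equality if and only if $X$ is congruent to $\Lambda$.
\end{theo}

\begin{remark}
No assumption is made on the lattice of periods or on the separation of the points. The proof gives $c_f=c\,f(1.66)$. This constant must be exponentially small in $s$, as the hexagonal close packing shows.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th1}]
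Replacing $\Gamma$ by a sublattice multiplies both sides of \eqref{main} by the index. So we may assume that $\Gamma$ has no nonzero vector shorter than $100$. The left-hand side of \eqref{main} equals
$$
H(X)=E(X)-\mu N+p|\T| .
$$

Suppose first that $X$ is a packing of diameter $D$, with $D$ as in \eqref{defD}. We add Propositions \ref{near} and \ref{far} to $p$ times Proposition \ref{volume}. Since $pv_0/4=W/6$, the total coefficient of $\Theta$ is
$$
\frac W6-w(\sqrt2)-\frac16\sum_{|z|\ge\sqrt3}w(|z|)=2w(1)=s .
$$
Therefore
\begin{align*}
H(X)\ge{}&\sum_{e\text{ active}}\Big(2F(1+t_e)-2+st_e-C_0\,p\,t_e^2\Big)\\
&+(cp-C)\,n_b+c\,f(1.66)\,n_h-Cs\,(0.96)^sf(1.66)\,(n_b+n_h).
\end{align*}
By \eqref{pmu}, the second line is at least $c\,f(1.66)\,n_*$ for $s$ large.

For the first line we use $e^{-u}-1+u\ge\frac13\min\{u^2,|u|\}$, which holds for all real $u$. Together with \eqref{f1}, \eqref{eta} and \eqref{pmu}, it gives, for $|t|\le5\eta$ and $s$ large,
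$$
2F(1+t)-2+st\ \ge\ \min\Big\{\frac{s^2t^2}6,\frac{s|t|}3\Big\}\ \ge\ (7C_0+1)\,s\,t^2\ \ge\ (C_0p+1)\,t^2 .
$$
We have shown that
$$
H(X)\ge\sum_{e\text{ active}}t_e^2+c\,f(1.66)\,n_* .
$$

Let $x$ be a cubic point whose neighbors are all good. Every edge of the $14$ cells at $x$ is then active. These cells are infinitesimally rigid and are glued along triangles, so $\Delta(x)\le C\sum t_e^2$, the sum being over their edges. There are at most $Cn_*$ other points, and $\Delta\le1$. This proves \eqref{main} for packings of diameter $D$, with $c_f=c\,f(1.66)$.

Now let $X$ be arbitrary. If two points are at distance less than $D$, we delete the $\Gamma$-orbit of one of them. By \eqref{f1} and \eqref{defD}, this lowers $E$ by at least $2f(D)\ge6s\ge\mu+1$. So it lowers $H$ by at least $1$. After $k$ such deletions we reach a packing $X'$ of diameter $D$, with $H(X)\ge H(X')+k$. Each deleted point is bonded to at most $C$ points of $X'$. Hence the sums of $\Delta$ for $X$ and for $X'$ differ by at most $Ck$. This gives \eqref{main}, after decreasing $c$ if necessary.

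The last assertion follows from Remark \ref{rigid}.
\end{proof}

\subsection{Stationary point processes}

We pass to general configurations by closing a window into a torus. From now on $f$ is as in Theorem \ref{th1}, and $s_0\ge9$.

\begin{lem}\label{window}
There are $c_f',C_f>0$ such that, for every $L\ge1$ and every finite set $X\subset[0,L]^3$,
$$
\sum_{x\ne y\in X}f(|x-y|)\ \ge\ \mu\,\#X-pL^3-C_fL^2+c_f'\sum_{x\in X}\Delta(x).
$$
\end{lem}

\begin{proof}
By the deletion argument of the previous proof, we may assume that $X$ is a packing of diameter $D$. We apply Theorem \ref{th1} to $X+(L+2)\Z^3$. The copies of $X$ are at distance at least $2$ from each other, so $\Delta$ is unchanged. By \eqref{f3}, a point at distance $h$ from the boundary of the cube has interaction at most $C(h+2)^{-6}$ with the other copies. These interactions add up to at most $CL^2$. Finally, $|\T|\le L^3+CL^2$.
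\end{proof}

\begin{theo}\label{th2}
Every simple stationary point process of intensity $1/v_0$ satisfies $\W\ge\zeta$. Equality holds if and only if the process is almost surely congruent to $\Lambda$.
\end{theo}

\begin{proof}
We apply Lemma \ref{window} to $X\cap[0,L)^3$, with $L$ an integer, and take expectations. Since $f>0$, the expectation of the left-hand side is at most $L^3\W/v_0$. For points at distance more than $1.2$ from the boundary, the restriction to the cube does not change $\Delta$. Dividing by $L^3/v_0$ and letting $L\to\infty$, we obtain
$$
\W\ \ge\ \mu-pv_0+c_f'\,v_0\,\E\sum_{x\in X\cap[0,1)^3}\Delta(x),
$$
and $\mu-pv_0=\zeta$. If $\W=\zeta$, then $\Delta\equiv0$ almost surely, by stationarity. By Remark \ref{rigid}, $X$ is almost surely empty or congruent to $\Lambda$. As the intensity is $1/v_0$, it is empty with probability zero. The converse is clear.
\end{proof}

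\section{Miscellaneous consequences}\label{sec6}

\subsection{Specific potentials}

We return to an arbitrary density $\rho$. The fcc lattice of this density has nearest neighbor distance $a=(\sqrt2/\rho)^{1/3}$. Following \cite{CKMRV}, a locally finite set $X$ has density $\rho$ if $\#(X\cap B(0,r))/|B(0,r)|\to\rho$. Its lower energy is
$$
\liminf_{r\to\infty}\frac1{\#(X\cap B(0,r))}\sum_{x\ne y\in X\cap B(0,r)}f(|x-y|).
$$

\begin{coro}\label{cor1}
Let $f$ be admissible with $s_f(a)\ge s_0$. Then the fcc lattice has the least lower energy among all configurations of density $\rho$. Up to isometries, it is the only minimizer among periodic configurations and among stationary point processes. This applies to
$$
\begin{array}{ll}
f(r)=r^{-s} & \text{for } s\ge s_0\text{ and every }\rho,\\[1mm]
f(r)=e^{-\alpha r^2} & \text{for } 2\alpha a^2\ge s_0,\\[1mm]
f(r)=e^{-\lambda r}/r\quad & \text{for } 1+\lambda a\ge s_0 .
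\end{array}
$$
\end{coro}

\begin{proof}
We rescale so that $a=1$ and $f(1)=1$. We cover $B(0,r)$ by disjoint cubes of side $L$, and apply Lemma \ref{window} to the points of $X\cap B(0,r)$ in each cube. The interactions between different cubes are positive and may be dropped. Letting $r\to\infty$ shows that the lower energy is at least $\mu-pv_0-C_fv_0/L$, which tends to $\zeta$ as $L\to\infty$. Uniqueness is contained in Theorems \ref{th1} and \ref{th2}.
\end{proof}

\subsection{The constant in the Riesz energy asymptotics}

Let $\mathcal E_s(K,N)$ be the minimum of $\sum_{i\ne j}|x_i-x_j|^{-s}$ over $N$ points of a set $K$. For $s>3$, Hardin and Saff \cite{HS} proved that $\mathcal E_s([0,1]^3,N)/N^{1+s/3}$ has a limit $C_{s,3}$. The same constant governs the minimal energy on compact three-dimensional manifolds, such as the sphere $\mathbb S^3$; see \cite{BrHS}.

\begin{coro}\label{cor2}
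For $s\ge s_0$,
$$
\mathcal E_s([0,1]^3,N)=C_{s,3}\,N^{1+s/3}+O\big(N^{(2+s)/3}\big),\qquad
C_{s,3}=2^{-s/6}\sum_{z\in\Lambda\setminus\{0\}}|z|^{-s}.
$$
\end{coro}

\begin{proof}
Let $L^3=Nv_0$. By Lemma \ref{window}, any $N$ points of $[0,L]^3$ have energy at least $N\zeta-O(N^{2/3})$. By averaging, some translate of $\Lambda$ has at least $N$ points in this cube, and any $N$ of them have energy at most $N\zeta$. Rescaling to the unit cube multiplies energies by $L^s=2^{-s/6}N^{s/3}$.
\end{proof}

\begin{remark}
The conjectures of \cite{BrHS} for small $s$ are motivated by analytic continuation in $s$. By Corollary \ref{cor2}, the continuation of $C_{s,3}$ from large $s$ is the Epstein zeta function of the fcc lattice of density one. At $s=1$ this is the renormalized Coulomb energy of that lattice. The classical Madelung computations give a smaller value for the body-centered cubic lattice, see \cite{Lewin}. So in dimension $3$ the minimal renormalized Coulomb energy is not obtained by this continuation.
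\end{remark}

\end{document}
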